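\documentclass[oneside,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\title{A bound for the number of simple modules over Lie algebras in
positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\bb}{\mathfrak b}
\newcommand{\pp}{\mathfrak p}
\newcommand{\lev}{\mathfrak l}
\newcommand{\ab}{\mathfrak a}
\newcommand{\B}{\mathcal B}
\newcommand{\Pc}{\mathcal P}
\newcommand{\D}{\mathcal D}
\newcommand{\Zz}{\mathcal Z}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Oo}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\HH}{{\rm H}}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\mt}{mt}
\DeclareMathOperator{\tr}{tr}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\numberwithin{equation}{section}

\begin{document}

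\begin{abstract}
Let $\g$ be the Lie algebra of a simply connected semisimple group of
rank $r$ in odd, very good characteristic $p$. We prove Humphreys'
conjecture that $\g$ has at most $p^r$ simple modules with any given
$p$-character. The main step is geometric: the sum of the Betti numbers
of the zero locus of an element of ${\rm Lie}({\bf G})$ on a complex
flag variety ${\bf G}/{\bf P}$ never exceeds that of ${\bf G}/{\bf P}$.
We deduce Feldvoss's conjecture for all restricted Lie algebras of
dimension less than $p$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\g$ be a finite dimensional restricted Lie algebra over an
algebraically closed field $k$ of characteristic $p>0$. Each simple
$\g$-module has a $p$-character $\chi\in\g^*$, and is then a module over
the reduced enveloping algebra $U_\chi(\g)$. We are concerned with the
number $n(\chi)$ of isomorphism classes of simple $U_\chi(\g)$-modules.

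Suppose first that $\g$ is the Lie algebra of a simply connected
semisimple group of rank $r$ with Weyl group $W$. By a theorem of Curtis,
$n(0)=p^r$. If $\chi$ has standard Levi form then baby Verma modules have
simple heads, and so $n(\chi)\leq p^r$ (\cite{FP}, \cite{Jan}). This
covers the nilpotent characters in type ${\bf A}$. In other types the
heads need not be simple, as one sees for subregular characters
\cite{JanSub}. Humphreys conjectured that nevertheless $n(\chi)\leq p^r$
for all $\chi$ (\cite{Hum}, Section 10). He also suggested that for
nilpotent $\chi$ a block of $U_\chi(\g)$ has at most $|W|$ simple
modules. Both questions are discussed in the survey \cite{BF}.

When $p$ exceeds the Coxeter number, Bezrukavnikov, Mirkovi\'c and
Rumynin count the simple modules in a block in terms of Springer fibers
(\cite{BMR}, \cite{BMRII}). This does not by itself give the bound. The
cohomology of a Springer fiber is in general not a quotient of that of
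the flag variety. It need not even embed into the regular representation
of $W$: for the subregular orbit in type ${\bf G}_2$ it contains a
one-dimensional representation twice. We prove the following.

\begin{maintheorem}\label{th:A}
Let $\g$ be the Lie algebra of a simply connected semisimple group of
rank $r$ over $k$. Assume that $p$ is odd and very good. Then
$n(\chi)\leq p^r$ for every $\chi\in\g^*$, and each block of $U_\chi(\g)$
has at most $|W|$ simple modules.
\end{maintheorem}

\begin{maintheorem}\label{th:B}
Let $X={\bf G}/{\bf P}$ be a flag variety of a connected complex
reductive group, and $X^x$ the zero locus of the vector field defined by
$x\in{\rm Lie}({\bf G})$. Then
$\dim\HH^*(X^x,\C)\leq\dim\HH^*(X,\C)$.
\end{maintheorem}

The passage from Theorem \ref{th:B} to Theorem \ref{th:A} uses the
Azumaya property of crystalline differential operators, following
\cite{BMR} and \cite{BMRII}. An upper bound does not require the derived
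equivalence, and so primes below the Coxeter number are allowed. The
proof of Theorem \ref{th:B} starts from the torus action used by
De~Concini, Lusztig and Procesi \cite{DLP}, and from the intersection
complexes that govern the principal series of affine Hecke algebras
(\cite{KL}, \cite{CG}). These known tools suffice for nilpotent orbits
with abelian component group. We gain an additional factor of two, which
settles the component group $S_3$. The two remaining orbits,
${\bf F}_4(a_3)$ and ${\bf E}_8(a_7)$, are treated by lower bounds for
stalks of intersection complexes. No tables of Green functions are
needed.

For an arbitrary restricted Lie algebra let $\mt(\g)$ be the largest
dimension of a torus in $\g$. Feldvoss conjectured that
$n(\chi)\leq p^{\mt(\g)}$, and this was proved for solvable $\g$ by
Feldvoss, Siciliano and Weigel \cite{FSW}. Theorem \ref{th:A} leads to:

\begin{maintheorem}\label{th:C}
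Let $\g$ be a restricted Lie algebra over $k$ with $\dim\g<p$. Then
$n(\chi)\leq p^{\mt(\g)}$ for every $\chi\in\g^*$.
\end{maintheorem}

We do not treat Humphreys' conjecture at the primes excluded in Theorem
\ref{th:A}, nor Feldvoss's conjecture for $\dim\g\geq p$, where simple
Lie algebras of Cartan type appear.

\section{Preliminaries}\label{sec:prelim}

For a variety $Z$ we write $b(Z)$ for the sum of its Betti numbers and
$\eu(Z)$ for its Euler characteristic. Cohomology has coefficients in
$\C$ for complex varieties, and in ${\mathbb Q}_\ell$, $\ell\neq p$, for
varieties over $k$.

\subsection{Reduced enveloping algebras}\label{subsec:red}
A general reference is \cite{Jan}. Let $\bf G$ be simply connected and
semisimple over $k$, and let $p$ be odd and very good. Put
$\g={\rm Lie}({\bf G})$ and $U=U(\g)$. The algebra $U_\chi(\g)$ is the
quotient of $U$ by the relations $y^p-y^{[p]}=\chi(y)^p$. An invariant
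form identifies $\chi$ with an element of $\g$; let $s+e$ be its Jordan
decomposition. Centralizers of semisimple elements of $\g$ are Levi
subgroups. We denote by $\bf M$ the centralizer of $s$ and by $W_{\bf M}$
its Weyl group.

Let $\B$ be the variety of Borel subalgebras, and $\h$ the abstract
Cartan algebra. For $\lambda\in\h^*$ let $\B_{\chi,\lambda}$ be the
reduced variety of those $\bb\in\B$ for which $\chi|_\bb$ factors
through $\h$ and
\[
\lambda(y)^p-\lambda(y^{[p]})=\chi(y)^p\qquad (y\in\h).
\]
The baby Verma modules $U_\chi(\g)\otimes_{U_\chi(\bb)}k_{\lambda-\rho}$
form a vector bundle $\Zz$ on $\B_{\chi,\lambda}$; here the roots of
$\bb$ are taken to be positive. The Harish-Chandra center
${\mathfrak Z}=U^{\bf G}={\sf S}(\h)^W$ acts on $\Zz$ by $\lambda$.

The image of $s$ in $\h$ takes $|W|/|W_{\bf M}|$ values as $\bb$ runs
through the Borel subalgebras containing $s+e$. Hence the $W$-stable set
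$\Lambda_\chi=\{\lambda\mid\B_{\chi,\lambda}\neq\emptyset\}$ satisfies
\begin{equation}\label{eq:Lambda}
|\Lambda_\chi|=p^r\,|W|/|W_{\bf M}|.
\end{equation}
Every simple $U_\chi(\g)$-module is a quotient of a baby Verma module,
so its central character lies in $\Lambda_\chi/W$. Let $n(\chi,\lambda)$
be the number of simple modules with central character $\lambda$. The
stabilizer $W_\lambda$ is a parabolic subgroup of $W$.

We will use the following case of a result of Brown and Gordon on
unramified central characters (\cite{BG}, see also Section 5.2 of
\cite{BMR}). Let $\lev$ be a Levi subalgebra of $\g$, and let $Z$ be a
baby Verma module over a reduced enveloping algebra of $\lev$, of weight
$\lambda-\rho$. If $\lambda$ vanishes on all coroots of $\lev$, then the
direct factor of that algebra belonging to the central character of $Z$
is ${\rm End}_k(Z)$.

\subsection{Crystalline differential operators}\label{subsec:diff}
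Let $\widetilde\D$ be the sheaf on $\B$ of torus invariant crystalline
differential operators on the basic affine space. We need three facts
from Sections 2.2, 2.3, 3.1 and Proposition 3.4.1 of \cite{BMR}. They
hold for odd, very good $p$. The parameter in $\h^*$ is normalized so as
to agree with Section \ref{subsec:red}, and a prime denotes the
Frobenius twist.

\begin{itemize}
\item The sheaf $\widetilde\D$ is an Azumaya algebra over its center.
The spectrum of the center maps to ${\g^*}'\times\h^*$, compatibly with
the action of the center of $U$, and its reduced fiber over
$(\chi,\lambda)$ is $\B'_{\chi,\lambda}$.

\item Let $\D$ be the restriction of $\widetilde\D$ to this fiber, and
${\sf F}\colon\B_{\chi,\lambda}\to\B'_{\chi,\lambda}$ the Frobenius
morphism. Then ${\sf F}^*\D={\mathcal End}(\Zz)$, compatibly with the
homomorphisms from $U_\chi(\g)$.

\item One has ${\rm R}\Gamma(\B,\widetilde\D)=
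U\otimes_{\mathfrak Z}{\sf S}(\h)$, and ${\sf S}(\h)$ is free over
$\mathfrak Z$.
\end{itemize}

\subsection{Springer fibers}\label{subsec:spr}
Let $X$ be the variety of parabolic subalgebras of a given type for a
connected reductive group, in characteristic zero or in good
characteristic. Let $W_J$ be the corresponding subgroup of its Weyl
group. For a nilpotent element $e$ one has
$X^e=\{\pp\in X\mid e\in\pp\}$, and $\HH^*(X^e)$ is the space of
$W_J$-invariants in the cohomology of the Springer fiber of $e$
\cite{BM}.

In good characteristic the Springer representation on this cohomology is
the same as for the complex nilpotent element with the same Bala--Carter
label (\cite{Lus}, Section 24, and \cite{Sho}). Over $\C$ the odd
cohomology vanishes \cite{DLP}, so that
\begin{equation}\label{eq:even}
b(X^e)=\eu(X^e).
\end{equation}

Over $\C$ we also use two standard facts. The fixed locus on $X$ of a
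torus, or of a semisimple element of the group or of its Lie algebra, is
a disjoint union of flag varieties of the connected centralizer. The
Euler characteristic of a variety does not change when one passes to the
fixed locus of a torus.

\section{Chern characters of baby Verma modules}\label{sec:chern}

We keep the notation of Sections \ref{subsec:red} and \ref{subsec:diff}.
Let $\lambda\in\Lambda_\chi$. Replacing it by a conjugate, we assume
that $W_\lambda=W_J$ for a set $J$ of simple roots. Let
$q\colon\B\to{\bf G}/{\bf P}_J$ be the projection, and put
$\Pc_{\chi,\lambda}=q(\B_{\chi,\lambda})$.

For a simple $U_\chi(\g)$-module $S$ choose a primitive idempotent
$\varepsilon_S$ with $\varepsilon_SS\neq0$. Thus
$\dim\varepsilon_SN=[N:S]$ for every finite dimensional
$U_\chi(\g)$-module $N$. In this section $S$ runs through the simple
modules with central character $\lambda$.

\begin{lemma}\label{lem:indep}
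The classes ${\rm ch}(\varepsilon_S\Zz)\in\HH^*(\B_{\chi,\lambda})$ are
linearly independent.
\end{lemma}

\begin{proof}
Suppose that $\sum c_S\,{\rm ch}(\varepsilon_S\Zz)=0$. One has
${\sf F}^*(\varepsilon_S\D)=\varepsilon_S\Zz\otimes\Zz^\vee$, and
${\sf F}^*$ is bijective on cohomology. Hence
$\sum c_S\,{\rm ch}(\varepsilon_S\D)=0$.

Let $\Ff$ be a coherent $\D$-module. As $\D$ is an Azumaya algebra,
there is an isomorphism of sheaves
$\D\otimes_\Oo(\varepsilon_S\D\otimes_\D\Ff)\simeq
\varepsilon_S\D\otimes_\Oo\Ff$. The Riemann--Roch theorem for singular
varieties (\cite{Ful}, Chapter 18) gives
\[
\sum_i(-1)^i[\HH^i(\Ff):S]=\sum_i(-1)^i\dim\HH^i(\varepsilon_S\Ff)
=\int{\rm ch}(\varepsilon_S\D)\,{\rm ch}(\D)^{-1}\cap\tau(\Ff).
\]
Consider the functional $c=\sum c_S[\,-:S]$ on the Grothendieck group of
finite dimensional $U$-modules. We see that it vanishes on
$[{\rm R}\Gamma(\Ff)]$ for every $\Ff$.

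Now fix $S$. The complex $\widetilde\D\otimes^{\rm L}_US$ is bounded,
since $U$ has finite global dimension. Its cohomology sheaves are
coherent, and are supported on the disjoint union of the varieties
$\B'_{\chi,\mu}$, $\mu\in W\lambda$. Moreover,
\[
{\rm R}\Gamma(\B,\widetilde\D\otimes^{\rm L}_US)
=S\otimes_{\mathfrak Z}{\sf S}(\h).
\]
Take the generalized $\lambda$-eigenspaces of ${\sf S}(\h)$. On the
right one gets a nonzero module with all composition factors isomorphic
to $S$. On the left one gets the hypercohomology of a complex whose
cohomology sheaves have finite filtrations by coherent $\D$-modules.
Thus a positive multiple of $[S]$ is an integral combination of classes
$[{\rm R}\Gamma(\Ff)]$. It follows that $c_S=c([S])=0$.
\end{proof}

\begin{lemma}\label{lem:upper}
One has $n(\chi,\lambda)\leq b(\Pc_{\chi,\lambda})$.
\end{lemma}

\begin{proof}
On $\Pc_{\chi,\lambda}$ consider the tautological bundle $\pp$ of
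parabolic subalgebras and its Levi quotient $\lev$. The form $\chi$
descends to $\lev$, and so we have a bundle of algebras $U_\chi(\lev)$.
The Harish-Chandra center of the Levi subgroup maps to its center. Let
$\mathcal A$ be the direct factor belonging to the central character of
the baby Verma modules of weight $\lambda-\rho$. It is locally free.

These baby Verma modules over $\lev$ form a bundle $\Zz_\lev$ on
$\B_{\chi,\lambda}$. Since $\lambda$ vanishes on the coroots of $\lev$,
Section \ref{subsec:red} gives
$q^*{\mathcal A}=\Zz_\lev\otimes\Zz_\lev^\vee$. By transitivity of
induction,
\[
\Zz\otimes\Zz_\lev^\vee\simeq
q^*\bigl(U_\chi(\g)\otimes_{U_\chi(\pp)}{\mathcal A}\bigr)
\]
as bundles of $U_\chi(\g)$-modules. Hence the classes
${\rm ch}(\varepsilon_S\Zz)\,{\rm ch}(\Zz_\lev^\vee)$ lie in
$q^*\HH^*(\Pc_{\chi,\lambda})$. They are linearly independent by Lemma
\ref{lem:indep}, because ${\rm ch}(\Zz_\lev^\vee)$ is invertible.
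\end{proof}

\section{Zeros of vector fields on flag varieties}\label{sec:zeros}

In Sections \ref{sec:zeros}--\ref{sec:E8} the ground field is $\C$. Here
we prove Theorem \ref{th:B}, postponing two lemmas on exceptional orbits
to the next two sections.

We begin with a reduction. If $x=s+e$ is the Jordan decomposition then
$X^x=(X^s)^e$. The components of $X^s$ are flag varieties, and their
Euler characteristics add up to $\eu(X)=b(X)$. So we may assume that
$x=e$ is nilpotent. By (\ref{eq:even}) we have to show that
$\eu(X^e)\leq\eu(X)$. Passing to the fixed locus of a maximal torus in
the centralizer of $e$, we may assume that $e$ is distinguished. Both
sides are multiplicative in products. From now on, therefore,
\[
\text{$\bf G$ is simple and adjoint, $e$ is distinguished, and
${\bf P}\neq{\bf G}$.}
\]

Include $e$ in an ${\mathfrak{sl}}_2$-triple $(e,h,f)$. Let $\bf L$ be
the centralizer of $h$, let $\bf T$ be a maximal torus of $\bf L$, and
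let $V$ be the eigenspace of ${\rm ad}\,h$ with eigenvalue $2$. The orbit
${\bf L}e$ is open in $V$. The stabilizer $A$ of $e$ in $\bf L$ is
finite. It is an elementary abelian $2$-group or $S_3$, with two
exceptions: $A=S_4$ for the orbit ${\bf F}_4(a_3)$, and $A=S_5$ for the
orbit ${\bf E}_8(a_7)$ (see \cite{CM}).

An irreducible representation $\varphi$ of $A$ defines an equivariant
local system on ${\bf L}e$. Let $K_\varphi$ be its intersection complex
on $V$, shifted so that the local system sits in degree zero. Put
\[
m_\varphi=\sum_i\dim{\mathcal H}^i(K_\varphi)_0,\qquad
a_\varphi=[\HH^*(X^e):\varphi].
\]

Each component $Y$ of $X^h$ is a flag variety of $\bf L$. The variety
$\widetilde Y=\{(\pp,v)\in Y\times V\mid v\in\pp\}$ is a vector bundle
over $Y$, and the projection $\pi_Y\colon\widetilde Y\to V$ is proper.
Its fibers over $0$ and over $e$ are $Y$ and $Y\cap X^e$.

\begin{lemma}\label{lem:half}
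The sum of $\eu(Y)$ over the components $Y$ that meet $X^e$ is at most
$\frac12\eu(X)$.
\end{lemma}

\begin{proof}
The number $\mu(Y)=\tr(h,\g/\pp)$ does not depend on $\pp\in Y$. Let
$\pp\in Y\cap X^e$. Then $f\notin\pp$, for otherwise the triple would lie
in a Levi subalgebra of $\pp$, and $e$ would not be distinguished. Thus
the ${\bf SL}_2$-orbit of $\pp$ is a projective line. The anticanonical
bundle of $X$ has degree $-\mu(Y)$ on this line, and so $\mu(Y)<0$.

An element of ${\bf SL}_2$ that sends $h$ to $-h$ permutes the components
of $X^h$ and changes the sign of $\mu$. Hence the components with
$\mu<0$ contribute at most one half of $\eu(X^h)=\eu(X)$.
\end{proof}

\begin{lemma}\label{lem:mult}
The following hold.
\begin{enumerate}
\item $\sum_\varphi a_\varphi\tr(\sigma,\varphi)\geq0$ for every
$\sigma\in A$.
\item $\eu(X)\geq2\sum_\varphi m_\varphi a_\varphi$.
\item If $a_\varphi>0$, then $K_\varphi[-i]$ is a direct summand of
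${\rm R}\pi_{Y*}\C$ for some $Y$ and some even $i$, and
$m_\varphi\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Lefschetz formula and the vanishing of odd cohomology, the sum in
(1) equals $\eu((X^\sigma)^e)$. This is nonnegative by (\ref{eq:even}),
applied to the connected centralizer of $\sigma$.

The torus generated by $h$ preserves $X^e$ and commutes with $A$. So
$\eu((X^\sigma)^e)=\sum_Y\eu((Y\cap X^e)^\sigma)$ for all $\sigma$, and
consequently
\begin{equation}\label{eq:aphi}
a_\varphi=\sum_{Y,\,i}(-1)^i[\HH^i(Y\cap X^e):\varphi].
\end{equation}
By the equivariant decomposition theorem \cite{BL}, the multiplicity
$[\HH^i(Y\cap X^e):\varphi]$ is the number of summands $K_\varphi[-i]$ in
${\rm R}\pi_{Y*}\C$. Taking the stalk at the origin, we obtain
\[
\eu(Y)=b(Y)\geq\sum_{\varphi,\,i}m_\varphi\,[\HH^i(Y\cap X^e):\varphi].
\]
Together with (\ref{eq:aphi}) and Lemma \ref{lem:half} this gives (2).
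The first assertion of (3) also follows from (\ref{eq:aphi}).

Put $R=\HH^*_{\bf T}({\rm pt})$. The $\bf T$-equivariant
${\rm Ext}$-algebra of ${\rm R}\pi_{Y*}\C$ is the equivariant
Borel--Moore homology of $\widetilde Y\times_V\widetilde Y$ (cf.\
\cite{CG}, Section 8.6). This variety is stratified by vector bundles
over the $\bf L$-orbits in $Y\times Y$, and each orbit is an affine space
bundle over a flag variety of $\bf L$. Its Borel--Moore homology is
therefore even, and the ${\rm Ext}$-algebra is free over $R$. So the
direct summand ${\rm Ext}^*_{\bf T}(K_\varphi,K_\varphi)$ is nonzero and
torsion free. If $m_\varphi=0$, then $K_\varphi$ is extended by zero from
$V\setminus0$, and this summand is a module over
$\HH^*_{\bf T}(V\setminus0)$. The latter ring is killed by the product of
the weights of $V$, which is nonzero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
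One has $\eu(X^e)=\sum a_\varphi\dim\varphi$. By Lemma \ref{lem:mult}(2)
it is enough to show that
\begin{equation}\label{eq:goal}
\sum_\varphi a_\varphi\,(2m_\varphi-\dim\varphi)\geq0.
\end{equation}
Only the terms with $a_\varphi>0$ matter, and for them $m_\varphi\geq1$.
If $A$ is abelian or $S_3$, then $\dim\varphi\leq2$ and all terms are
nonnegative.

If $A=S_5$ then $\dim\varphi\leq6$, while $m_\varphi\geq3$ for nontrivial
$\varphi$ by Lemma \ref{lem:E8} below. Again all terms are nonnegative.

Let $A=S_4$. By Lemma \ref{lem:F4} below there is a three-dimensional
irreducible representation $\varphi_0$ with $m_{\varphi_0}=2$. List the
irreducible representations as the trivial one, the sign, the
two-dimensional one, $\varphi_0$, and $\varphi_0\otimes{\rm sgn}$.
Whenever $a_\varphi>0$, the number $2m_\varphi-\dim\varphi$ is at least
\[
1,\quad1,\quad0,\quad1,\quad-1,
\]
respectively. Choose an odd permutation $\sigma$ with
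$\tr(\sigma,\varphi_0)=1$; either a transposition or a $4$-cycle will do.
Its traces are $1,-1,0,1,-1$. Hence the sum in (\ref{eq:goal}) is at
least $\sum a_\varphi\tr(\sigma,\varphi)$, and Lemma \ref{lem:mult}(1)
applies.
\end{proof}

\section{The orbit ${\bf F}_4(a_3)$}\label{sec:F4}

For this orbit $V=\C^2\otimes{\sf S}^2\C^3$ is the space of pairs of
ternary quadratic forms, and $\bf L$ acts through the image of
${\bf GL}_2\times{\bf GL}_3$.

\begin{lemma}\label{lem:F4}
There is an irreducible representation $\varphi_0$ of $A$ with
$\dim\varphi_0=3$ and $m_{\varphi_0}=2$.
\end{lemma}

\begin{proof}
Consider
$I=\{(q_1,q_2,z)\in V\times\Pp^2\mid q_1(z)=q_2(z)=0\}$. It is a vector
bundle over $\Pp^2$, and the equivariant projection $\pi\colon I\to V$
has degree four. The fiber over $0$ is $\Pp^2$. A nonzero pair has an
infinite fiber only if $q_1$ and $q_2$ have a common factor. Such pairs
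form a locus of codimension four, and their fibers are curves. Thus $\pi$
is small.

The monodromy on the four points is doubly transitive, because the
variety of pairs of forms with two distinct marked common zeros is
irreducible. Therefore ${\rm R}\pi_*\C=\C\oplus K_{\varphi_0}$, with
$\varphi_0$ irreducible of dimension three. It follows that
$m_{\varphi_0}=b(\Pp^2)-1=2$.
\end{proof}

\section{The orbit ${\bf E}_8(a_7)$}\label{sec:E8}

For this orbit $V=\C^4\otimes\bigwedge^2\C^5$, and $\bf L$ is the image
of ${\bf GL}_4\times{\bf GL}_5$ in ${\bf GL}(V)$. The forty weights of
$V$ are
\[
(i,jk)=x_i+y_j+y_k,\qquad 1\leq i\leq4,\quad 1\leq j<k\leq5.
\]
They are permuted transitively by the Weyl group
$W_{\bf L}=S_4\times S_5$. For a weight $\beta$ let $v_\beta\in V$ be a
weight vector, and $H_\beta\subset{\rm Lie}({\bf T})$ the kernel of
$\beta$. We regard $R=\HH^*_{\bf T}({\rm pt})$ as the ring of polynomials
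on ${\rm Lie}({\bf T})$. Degrees of elements of $R$ are polynomial
degrees. Let $\Delta\in R$ be the product of all the weights.

\begin{lemma}\label{lem:E8}
If $\varphi$ is nontrivial and $a_\varphi>0$, then $m_\varphi\geq3$.
\end{lemma}

\begin{proof}
Write $K=K_\varphi$ and $m=m_\varphi$. We know that $m\geq1$. Assume that
$m\leq2$.

\smallskip
{\it Step 1. The stalks of $K$ at $0$ and at $v_\beta$ lie in even,
strictly positive degrees.}

Choose $Y$ as in Lemma \ref{lem:mult}(3). The fiber of $\pi_Y$ over $0$
is $Y$. The fiber over $v_\beta$ is stable under a Borel subgroup of
$\bf L$ fixing the line $\C v_\beta$, and so is a union of Schubert
cells. Hence both stalks are even.

The group $\bf L$ contains the scalars, and ${\bf L}/\C^*$ is a connected
Galois covering, with group $A$, of the open orbit in $\Pp(V)$. Let
$\nu\colon\overline P\to\Pp(V)$ be the normalization of $\Pp(V)$ in this
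covering. The closed orbit $C=\Pp^3\times{\rm Gr}_{2,5}$ contains all the
points $[v_\beta]$. Since $\dim C>0$, the preimage $\nu^{-1}(C)$ is
connected by the Fulton--Hansen theorem \cite{FH}. By equivariance it is
an unramified covering of the simply connected variety $C$. So $\nu$ is
bijective over $C$, and the local monodromy group at $v_\beta$ is the
whole of $A$. The same is true at the origin, the open orbit being a
cone. As $\varphi^A=0$, both stalks vanish in degree zero.

\smallskip
{\it Step 2. The intersection form at the origin.}

Let $\iota$ be the embedding of the origin. Let $d_1,\dots,d_m$ be the
cohomological degrees of a homogeneous basis of the stalk $\iota^*K$. By
Step 1 and the support condition for intersection complexes, they are
even and $2\leq d_i\leq38$. The representation $\varphi$ is orthogonal,
so $K$ is self-dual up to a shift. Thus $\HH^*_{\bf T}(\iota^!K)$ and
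$\HH^*_{\bf T}(\iota^*K)=\HH^*_{\bf T}(V,K)$ are dual free $R$-modules,
with bases in cohomological degrees $80-d_i$ and $d_i$.

In dual bases the natural map
$\HH^*_{\bf T}(\iota^!K)\to\HH^*_{\bf T}(\iota^*K)$ is given by the Gram
matrix $M$ of the equivariant intersection form. This matrix is
symmetric, and
\[
\deg M_{ij}=40-\tfrac12(d_i+d_j).
\]
The third term of the long exact sequence containing this map is
$\HH^*_{\bf T}(V\setminus0,K)$, which is killed by $\Delta$. Hence $M$ is
injective, and
\[
{\rm Coker}\,M=\HH^*_{\bf T}(V\setminus0,K).
\]
In particular, $\det M$ is a scalar multiple of a product of weights.

Since $K$ is $\bf L$-equivariant, the ideal generated by $\det M$ and the
ideal generated by the entries of $M$ are $W_{\bf L}$-stable. So $\det M$
is proportional to a power of $\Delta$. Its degree $40m-\sum d_i$ is
therefore divisible by $40$. This excludes $m=1$, and we get
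\begin{equation}\label{eq:det}
m=2,\qquad d_1+d_2=40,\qquad \det M\in\C^*\Delta.
\end{equation}

\smallskip
{\it Step 3. A graph on the set of weights.}

Join two distinct weights $\beta,\beta'$ by an edge if all entries of $M$
vanish on $H_\beta\cap H_{\beta'}$. This defines a $W_{\bf L}$-invariant
graph $\Gamma$. We claim that its valency is even and positive.

Fix $\beta$. By (\ref{eq:det}) the restriction of $M$ to $H_\beta$ has
generic rank one. Over the polynomial ring $R/\beta$ we can write
\[
M|_{H_\beta}=g\cdot(w_iw_j)_{i,j=1,2},
\]
where $g,w_1,w_2$ are homogeneous and $w_1,w_2$ are coprime. Put
$\gamma=\deg g$. Then $\deg w_i=\frac12(40-d_i-\gamma)$ whenever
$w_i\neq0$, and so $\gamma$ is even.

Consider the restriction map
\[
{\rm Coker}\,M=\HH^*_{\bf T}(V\setminus0,K)\longrightarrow
\HH^*_{\bf T}(\C^*v_\beta,K).
\]
The vectors of $V$ annihilated by $H_\beta$ are the multiples of
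$v_\beta$. By the localization theorem the map is an isomorphism at the
generic point of $H_\beta$, and in particular it is nonzero. By Step 1
its target is a free $R/\beta$-module with generators in positive
cohomological degrees. Project to a suitable generator, of degree $d>0$.
We obtain a nonzero row $(u_1,u_2)$ over $R/\beta$ which annihilates
$M|_{H_\beta}$, with $\deg u_i=\frac12(d_i-d)$. It is a polynomial
multiple of $(w_2,-w_1)$. Since $d_1+d_2=40$, the multiplier has degree
$\frac12(\gamma-d)$. Hence $\gamma\geq d>0$.

It remains to see that $\gamma$ is the valency of $\beta$. Along the zero
set of $g$ in $H_\beta$ the determinant of $M$ vanishes to order at least
two. By (\ref{eq:det}), the irreducible factors of $g$ are therefore
exactly the forms $\beta'|_{H_\beta}$ with $\beta'$ adjacent to $\beta$.
The span of two weights contains no third weight. So these forms are
pairwise nonproportional, and $\Delta$ is a unit times $\beta\beta'$ at
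the generic point of $H_\beta\cap H_{\beta'}$. If $\beta'^2$ divided $g$,
we would have $\Delta\in(\beta,\beta'^2)^2$, which is thus impossible.
This proves the claim.

\smallskip
{\it Step 4. Odd cycles.}

Call a set of weights {\it free} if it is linearly independent and its
span contains no other weight. The vertices of a cycle of odd length
$2l+1$ in $\Gamma$ cannot form a free set. Indeed, suppose they do, and
take them as part $t_1,\dots,t_{2l+1}$ of a system of linear coordinates.
Then $\Delta$ vanishes to order exactly $2l+1$ along the subspace
$t_1=\dots=t_{2l+1}=0$. On the other hand, each monomial of each entry of
$M$ involves at least one end of every edge of the cycle, and hence at
least $l+1$ of the $t_i$. So $\det M$ vanishes to order at least $2l+2$,
contrary to (\ref{eq:det}).

The group $W_{\bf L}$ has five orbits on pairs of distinct weights
$(i,J)$, $(i',J')$, where $J$ and $J'$ are two-element sets. They are
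listed below, with their contributions to the valency.
\[
\begin{array}{c|c|c|c}
 & |J\cap J'| & \text{valency} & \text{a free triangle}\\ \hline
i\neq i' & 2 & 3 & (1,12),\ (2,12),\ (3,12)\\
i=i' & 1 & 6 & (1,12),\ (1,13),\ (1,14)\\
i\neq i' & 1 & 18 & (1,12),\ (2,13),\ (3,14)\\
i=i' & 0 & 3 & \\
i\neq i' & 0 & 9 &
\end{array}
\]
The three triangles are free, since each of their vertices involves a
coordinate that the other two do not, and the coefficients of a linear
combination of weights that equals a weight add up to one. Hence the
first three orbits do not occur in $\Gamma$. The valency being even and
positive, both of the last two orbits occur. In other words, $(i,J)$ and
$(i',J')$ are adjacent whenever $J\cap J'=\emptyset$. Thus $\Gamma$
contains the pentagon
\[
(1,12),\quad(2,34),\quad(3,15),\quad(4,23),\quad(1,45).
\]

These five weights are linearly independent. Suppose that their
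combination with coefficients $c_1,\dots,c_5$ is a weight $(i,J)$. If
$i=1$, then $c_2=c_3=c_4=0$, and $J$ is $12$ or $45$. If $i\in\{2,3,4\}$,
then $c_i=1$, the other two of $c_2,c_3,c_4$ vanish, and $c_5=-c_1$. In
each of these three cases one of $y_1,y_2$ has coefficient $c_1$, and one
of $y_4,y_5$ has coefficient $-c_1$. So $c_1=c_5=0$. Hence the pentagon
is free, which is a contradiction.
\end{proof}

\section{The number of simple modules}\label{sec:appl}

We return to the field $k$. The following is a more precise form of
Theorem \ref{th:A}.

\begin{theorem}\label{th:blocks}
In the notation of Section \ref{subsec:red}, one has
$n(\chi,\lambda)\leq|W_{\bf M}|/|W_\lambda|$ for all $\chi\in\g^*$ and
$\lambda\in\Lambda_\chi$.
\end{theorem}

\begin{proof}
We may assume that $W_\lambda=W_J$. The Borel subalgebras that contain
$s$, and for which the image of $s$ in $\h$ is the one prescribed by
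$\lambda$, form a copy of the flag variety of $\bf M$. The variety
$\B_{\chi,\lambda}$ is the Springer fiber of $e$ in it. As $\lambda$
vanishes on the coroots in $J$, the roots in $J$ vanish on this image of
$s$. So $q$ maps the flag variety of $\bf M$ onto a partial flag variety
$X$ of $\bf M$ with $b(X)=|W_{\bf M}|/|W_J|$, and
$\Pc_{\chi,\lambda}=X^e$.

The prime $p$ is good for $\bf M$. By Section \ref{subsec:spr} the number
$b(X^e)$ is the same as for the corresponding complex variety. Lemma
\ref{lem:upper} and Theorem \ref{th:B} now give
$n(\chi,\lambda)\leq b(X^e)\leq b(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
The simple modules in a block have the same central character, so there
are at most $|W|$ of them. Summing over central characters and using
(\ref{eq:Lambda}), we get
\[
n(\chi)\leq\sum_{\lambda\in\Lambda_\chi/W}\frac{|W_{\bf M}|}{|W_\lambda|}
=\frac{|W_{\bf M}|}{|W|}\,|\Lambda_\chi|=p^r.\qedhere
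\]
\end{proof}

For Theorem \ref{th:C} we use the classical reduction along abelian
ideals (\cite{SF}, Chapter 5). It requires a statement that allows
central extensions.

\begin{lemma}\label{lem:twisted}
Let $E$ be a restricted Lie algebra with a central element $c\neq0$ such
that $c^{[p]}=c$, and put $\g=E/kc$. If $\dim\g<p$, then $E$ has at most
$p^{\mt(\g)}$ simple restricted modules on which $c$ acts as $1$.
\end{lemma}

\begin{proof}
We use induction on $\dim\g$; the case $\g=0$ is clear. Recall that $\mt$
does not increase on passing to restricted subalgebras, and is additive
in extensions (\cite{Str}, Lemma 1.2.6). The modules in question are the
simple modules over $Q=U_0(E)/(c-1)$.

Suppose first that $\g\neq0$ is semisimple. Then $p\geq5$. By Block's
theorem \cite{Blo}, a minimal ideal of $\g$ is the tensor product of a
simple Lie algebra with a truncated polynomial ring. As $\dim\g<p$, it is
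simple. Simple Lie algebras of Cartan or Melikian type have dimension at
least $p$, so it is classical by the classification \cite{PS}. For a
classical simple Lie algebra of dimension less than $p$, the prime $p$ is
very good and the Killing form is nondegenerate. In particular, its
derivations are inner and its central extensions split. Hence $\g$ is the
Lie algebra of a simply connected semisimple group, and $E=\g\oplus kc$
as a Lie algebra. For $y\in\g$ the element $y^p-y^{[p]}$, formed with the
$p$-map of $\g$, is a scalar in $Q$. So $Q=U_\chi(\g)$ for some $\chi$,
and Theorem \ref{th:A} applies.

Otherwise $\g$ has a nonzero abelian restricted ideal. Choose a minimal
one, $\ab$, and let $\widetilde\ab$ be its preimage in $E$. The bracket of
$\widetilde\ab$ defines a $\g$-invariant alternating form on $\ab$. Its
radical is an ideal of $\g$ containing $\ab^{[p]}$. By minimality, the
form is either zero or nondegenerate.

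Assume that the form is zero, so that $\widetilde\ab$ is abelian. There
are $p^{\mt(\ab)}$ linear forms $\xi$ on $\widetilde\ab$ with
$\xi(y^{[p]})=\xi(y)^p$ and $\xi(c)=1$. Every simple $Q$-module has a
nonzero eigenspace for one of them. This eigenspace is a simple module
over the restricted subalgebra
\[
E_\xi=\{y\in E\mid\xi([y,\widetilde\ab])=0\},
\]
and the module is induced from it (\cite{SF}, Corollary 5.7.6). The
algebra $E_\xi/{\rm Ker}\,\xi$ is a central extension by $kc$ of a
restricted subalgebra of $\g/\ab$. By induction, the number of simple
$Q$-modules is at most $p^{\mt(\ab)}p^{\mt(\g/\ab)}=p^{\mt(\g)}$.

Assume finally that the form is nondegenerate. The subalgebra
$Q_1\subset Q$ generated by $\widetilde\ab$ is a central reduction of a
Weyl algebra, and hence a matrix algebra. Thus $Q=Q_1\otimes Q_2$, where
$Q_2$ is the centralizer of $Q_1$. By Jacobson's formula the Lie
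subalgebra $E+Q_1$ of $Q$ is closed under $p$-th powers, and so is
$E'=(E+Q_1)\cap Q_2$. All derivations of $Q_1$ are inner, whence
$E+Q_1=E'+Q_1$. It follows that $E'$ generates $Q_2$, and that
$E'/k=(E+Q_1)/Q_1$ is a restricted quotient of $\g/\ab$. By induction
$Q_2$ has at most $p^{\mt(\g/\ab)}$ simple modules, and the same is then
true of $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
Apply Lemma \ref{lem:twisted} to the subspace
$E=\g+k\cdot1\subset U_\chi(\g)$, with the associative $p$-th power as
$p$-map and with $c=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} G.~Benkart, J.~Feldvoss, {\it Some problems in the
representation theory of simple modular Lie algebras}, Contemp. Math.
{\bf 652} (2015); arXiv:1503.06762.

\bibitem{BL} J.~Bernstein, V.~Lunts, {\it Equivariant sheaves and
functors}, Lecture Notes in Math. {\bf 1578}, Springer, 1994.

\bibitem{BMR} R.~Bezrukavnikov, I.~Mirkovi\'c, D.~Rumynin, {\it
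Localization of modules for a semisimple Lie algebra in prime
characteristic}, Ann. of Math. {\bf 167} (2008), 945--991.

\bibitem{BMRII} R.~Bezrukavnikov, I.~Mirkovi\'c, D.~Rumynin, {\it
Singular localization and intertwining functors for reductive Lie
algebras in prime characteristic}, Nagoya Math. J. {\bf 184} (2006),
1--55.

\bibitem{Blo} R.~E.~Block, {\it Determination of the differentiably
simple rings with a minimal ideal}, Ann. of Math. {\bf 90} (1969),
433--459.

\bibitem{BM} W.~Borho, R.~MacPherson, {\it Partial resolutions of
nilpotent varieties}, Ast\'erisque {\bf 101--102} (1983), 23--74.

\bibitem{BG} K.~A.~Brown, I.~Gordon, {\it The ramification of centres:
Lie algebras in positive characteristic and quantised enveloping
algebras}, Math. Z. {\bf 238} (2001), 733--779.

\bibitem{CG} N.~Chriss, V.~Ginzburg, {\it Representation theory and
complex geometry}, Birkh\"auser, 1997.

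\bibitem{CM} D.~Collingwood, W.~McGovern, {\it Nilpotent orbits in
semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem{DLP} C.~De~Concini, G.~Lusztig, C.~Procesi, {\it Homology of the
zero-set of a nilpotent vector field on a flag manifold}, J. Amer. Math.
Soc. {\bf 1} (1988), 15--34.

\bibitem{FSW} J.~Feldvoss, S.~Siciliano, T.~Weigel, {\it Restricted Lie
algebras with maximal $0$-PIM}, Transform. Groups {\bf 21} (2016);
arXiv:1407.1902.

\bibitem{FP} E.~Friedlander, B.~Parshall, {\it Deformations of Lie
algebra representations}, Amer. J. Math. {\bf 112} (1990), 375--395.

\bibitem{Ful} W.~Fulton, {\it Intersection theory}, 2nd ed., Springer,
1998.

\bibitem{FH} W.~Fulton, J.~Hansen, {\it A connectedness theorem for
projective varieties, with applications to intersections and
singularities of mappings}, Ann. of Math. {\bf 110} (1979), 159--166.

\bibitem{Hum} J.~E.~Humphreys, {\it Modular representations of simple Lie
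algebras}, Bull. Amer. Math. Soc. {\bf 35} (1998), 105--122.

\bibitem{Jan} J.~C.~Jantzen, {\it Representations of Lie algebras in
prime characteristic}, in: Representation theories and algebraic
geometry, Kluwer, 1998, 185--235.

\bibitem{JanSub} J.~C.~Jantzen, {\it Subregular nilpotent representations
of Lie algebras in prime characteristic}, Represent. Theory {\bf 3}
(1999), 153--222.

\bibitem{KL} D.~Kazhdan, G.~Lusztig, {\it Proof of the Deligne--Langlands
conjecture for Hecke algebras}, Invent. Math. {\bf 87} (1987), 153--215.

\bibitem{Lus} G.~Lusztig, {\it Character sheaves V}, Adv. Math. {\bf 61}
(1986), 103--155.

\bibitem{PS} A.~Premet, H.~Strade, {\it Simple Lie algebras of small
characteristic VI. Completion of the classification}, J. Algebra
{\bf 320} (2008), 3559--3604.

\bibitem{Sho} T.~Shoji, {\it Green functions of reductive groups over a
finite field}, Proc. Sympos. Pure Math. {\bf 47}, Part 1 (1987),
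289--301.

\bibitem{Str} H.~Strade, {\it Simple Lie algebras over fields of positive
characteristic I}, de Gruyter, 2004.

\bibitem{SF} H.~Strade, R.~Farnsteiner, {\it Modular Lie algebras and
their representations}, Marcel Dekker, 1988.

\end{thebibliography}

\end{document}
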